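\documentclass[11pt,letterpaper]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\euc}{\mathrm{euc}}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}

\title{Generic regularity of collapsing constant scalar curvature K\"ahler metrics}
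\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for constant scalar curvature K\"ahler metrics on polarised manifolds with fixed Hilbert polynomial, all but an arbitrarily small part of the volume is covered by balls of definite radius on which the curvature and its derivatives are uniformly bounded. On these balls, collapse can only occur along isotropic orbits of a local torus action. We assume no bound on the Ricci curvature, entropy, diameter or Sobolev constant. The main input is a partial $C^0$ estimate with real exponents, which survives collapse and is proved using Aubin--Yau deformations. The result also applies to the continuity path. It shows that the continuity path of a K-semistable manifold locally subconverges to smooth cscK metrics on almost all of the volume, once the collapsing directions are unwrapped.
\end{abstract}

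\maketitle

\section{Introduction}

Let $(X,L)$ be a smooth complex polarised variety of dimension $n$. It is now known when $c_1(L)$ contains a constant scalar curvature K\"ahler (cscK) metric. Boucksom--Jonsson \cite{BJ26} characterised existence by $\widehat{\mathrm K}$-polystability, Darvas--Zhang \cite{DZ26a} by $\mathrm K^\beta$-stability when the automorphism group is discrete, and Trusiani \cite{Tru26} by uniform K-stability. Papazachariou \cite{Pap26} compared the first two notions algebraically and described K-semistability as the limit of $\mathrm K^\beta$-semistability.

These results do not say what happens to the metrics when stability is lost, or when $X$ degenerates in moduli. The expected answer goes back to Donaldson's discussion of toric surfaces \cite[\S7]{Don02}: the manifold should break into pieces which carry canonical metrics, together with regions which collapse along circles or tori. Tian--Zhang \cite[Question 6.3]{TZ26} recently raised a form of this problem for K-semistable manifolds. For Calabi--Yau manifolds, collapse along tori is the subject of the metric SYZ conjecture.

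The main difficulty is collapse. The compactness theorems of \cite{TV05,CW11} need a Sobolev inequality, and the partial $C^0$ estimate of \cite{Tia90,DS14} needs bounds on the Ricci curvature and on the volumes of balls. The estimates of Chen--Cheng \cite{CC21a} need an entropy bound relative to a fixed background. In the collapsing case, Cheeger--Tian \cite{CT06} bounded the curvature of Einstein $4$-manifolds away from finitely many balls. Yang Li \cite{Li22,Li23} obtained regularity on most of the volume for classes of one-parameter Calabi--Yau degenerations, using that the volume form is explicitly known. For cscK metrics neither the Ricci curvature nor the volume form is under control.

The aim of this paper is to prove the local part of Donaldson's picture on almost all of the volume, in every dimension. We write $S(\omega)=\tr_\omega\Ric(\omega)$.

\begin{definition}
Let $\cK(n,d)$ be the class of triples $(X,L,\omega)$ where $\dim X=n$, $L$ is very ample with $(L^n)\leq d$, and $\omega\in c_1(L)$ is a K\"ahler form such that
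\begin{equation}\label{eq:hyp}
 |S(\omega)-\tau\tr_\omega\omega_\FS|\leq d
\end{equation}
for some $\tau\in[0,d]$ and the Fubini--Study form $\omega_\FS$ of some basis of $H^0(X,L)$. We call $\omega$ \emph{twisted cscK} if $S(\omega)-\tau\tr_\omega\omega_\FS$ is constant.
\end{definition}

For $\tau=0$, condition \eqref{eq:hyp} says that the scalar curvature is bounded. Our main result is the following.

\begin{theorem}[See Section \ref{sec:proof}]\label{thm:main}
For every $\eps>0$ there is $C=C(n,d,\eps)$ with the following property. Let $(X,L,\omega)\in\cK(n,d)$. There is a set $X_\eps\subset X$ with $\int_{X\setminus X_\eps}\omega^n\leq\eps$ such that, for every $x\in X_\eps$, there is a holomorphic immersion
\[
 \Phi:B(z,C^{-1})\subset\C^n\longrightarrow X,\qquad \Phi(z)=x,\qquad |z|\leq C,
\]
satisfying the following conditions:
\begin{enumerate}
\item $C^{-1}\omega_\euc\leq\Phi^*\omega\leq C\omega_\euc$, $\|\Phi^*\omega\|_{C^{1,1/2}}\leq C$ and $\Phi^*\omega_\FS\leq C\omega_\euc$;
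\item if $\omega$ is twisted cscK, then $\|\Phi^*\omega\|_{C^k}\leq C(n,d,\eps,k)$ for every $k$;
\item on the image of $\Phi$ we have $\omega=\ddc\phi$ with $|\phi|\leq C$;
\item if $\Phi(y)=\Phi(y')$, then there is a diagonal unitary matrix $R$ such that $y'=Ry$ and $\Phi\circ R=\Phi$ wherever both sides are defined.
\end{enumerate}
\end{theorem}

Flat elliptic curves show that $\Phi$ cannot be taken injective. K3 surfaces acquiring a node show that a set of small volume has to be removed.

\begin{corollary}[See Section \ref{sec:moduli}]\label{cor:csck}
Fix a Hilbert polynomial and $\eps>0$. There are constants $r,C_k>0$ such that, if $(X,L)$ is a polarised manifold with this Hilbert polynomial and $\omega\in c_1(L)$ is cscK, then
\[
 \sup_{B_\omega(x,r)}|\nabla^k\mathrm{Rm}(\omega)|\leq C_k\qquad(k\geq0)
\]
for all $x$ outside a set of volume at most $\eps$.
\end{corollary}

This includes all polarised Calabi--Yau metrics, uniformly over the moduli space. Condition (iv) identifies the collapsing directions: by Corollary \ref{cor:alternative}, a sequence of such charts either subconverges without collapse or collapses along isotropic orbits of commuting holomorphic Killing fields. For K-semistable manifolds we obtain the following.

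\begin{corollary}[See Section \ref{sec:semistable}]\label{cor:semistable}
Let $(X,L)$ be K-semistable, with $L$ very ample. For $\tau\in(0,1]$, let $\omega_\tau$ solve the continuity path
\[
 S(\omega_\tau)-\bar S=\tau(\tr_{\omega_\tau}\omega_\FS-n),
\]
where $\bar S$ is the average scalar curvature. For every $\eps>0$ there are sets $X_{\tau,\eps}$, whose complements have $\omega_\tau$-volume at most $\eps$, with the following property. If $\tau_j\to0$ and $x_j\in X_{\tau_j,\eps}$, then in immersed holomorphic charts of fixed size centred at $x_j$ the metrics $\omega_{\tau_j}$ subconverge smoothly to a K\"ahler metric of constant scalar curvature $\bar S$. The alternative of Corollary \ref{cor:alternative} holds for these charts.
\end{corollary}

These statements are local. We do not prove that the limits are complete or finite in number, and we do not describe the metric on the exceptional set.

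Let us outline the proof of Theorem \ref{thm:main}. The usual partial $C^0$ estimate fails under collapse, since a section of $mL$ can only peak where $mL$ has almost trivial holonomy along the short loops. The main technical input is that the estimate is restored on most of the volume if real exponents are allowed.

\begin{theorem}[See Proposition \ref{prop:potential}]\label{thm:partial}
In the setting of Theorem \ref{thm:main}, for every $x\in X_\eps$ there are an effective $\R$-divisor $D_x$, with coefficients at least $C^{-1}$, and a function $g_x\leq0$ such that
\[
 \omega+\ddc g_x=[D_x],\qquad g_x\geq-C\ \text{ on }B_\omega(x,C^{-1}).
\]
\end{theorem}

We first replace $\omega$ by an Aubin--Yau deformation. These deformations were studied by Berman \cite{Ber19} and by Darvas--Zhang \cite{DZ26a,DZ26b}, and they are the Archimedean counterparts of the log-discrepancy metrics $P(\varphi+\beta^{-1}A_X)$ used in \cite{Pap26}. The deformed metric has Ricci curvature bounded below. Its volume form $\nu$ is close to $\omega^n$, and $\log\nu$ is a difference of psh metrics of bounded degree.

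From this last property alone we construct functions $U_1,\ldots,U_n$, which play the role of logarithmic radii of the collapsing circles. Twisting a weight by $\kappa\cdot U$, with $\kappa\in\R^n$, changes its holonomy. We show that the Bergman kernel, averaged over $\kappa$, is bounded below on most of the volume. The construction uses Kiselman's attenuation of singularities \cite{Kis78,Kis79} and Berndtsson's positivity theorem \cite{Bern06,Bern09}. Its inductive form is reminiscent of the complex cells of \cite{BN19}, and the use of Bergman spaces on tubes follows Nazarov \cite{Naz12}.

Exponential decay of the Bergman projection then produces twisted peak sections. We apply this to finitely many deformations at once, which lets us eliminate the twists by linear algebra. The outcome is Theorem \ref{thm:partial}, together with multivalued holomorphic coordinates. Finally, we run the integral estimates of Chen--Cheng \cite{CC21a} against the singular reference metric defined by these coordinates.

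\subsection*{Structure of the paper}
Section \ref{sec:prelim} contains our conventions and the Aubin--Yau deformations. In Section \ref{sec:radii} we construct the logarithmic radii and prove the averaged Bergman kernel estimate. In Section \ref{sec:peak} we construct peak sections and coordinates. Section \ref{sec:regularity} completes the proof of Theorem \ref{thm:main}, and Section \ref{sec:consequences} derives its consequences.

\section{Preliminaries and conventions}\label{sec:prelim}

Throughout, we fix $(X,L,\omega)\in\cK(n,d)$ and $\eps>0$. The letters $C,c$ denote positive constants depending only on $n,d,\eps$, and \emph{bounded} means bounded by such a constant unless we say otherwise.

\subsection{Metrics of bounded degree}
We use additive notation for line bundles and metrics, with $\ddc=\frac{i}{2\pi}\partial\bar\partial$ and $\Delta_\omega=\tr_\omega\ddc$. A volume form $\nu$ defines a metric $\log\nu$ on $K_X$, and $\Ric(\omega)=-\ddc\log\omega^n$. We write
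\[
 \omega=\ddc\varphi,\qquad \omega_\FS=\ddc\theta,\qquad \theta=\log\textstyle\sum_i|e_i|^2,\qquad \mu=\omega^n.
\]

The pairs $(X,L)$ form a bounded family, so $C_0L\pm K_X$ is ample for some $C_0=C_0(n,d)$. A metric has \emph{bounded degree} if it lives on $aL+bK_X$ with $a,b\in\mathbb Q$ bounded. Following the terminology of \cite{DS06}, we call a metric or function \emph{dsh} if it is a difference of two psh metrics of bounded degree. We may always take these to live on ample bundles. Since $|p-q|=2\max\{p,q\}-p-q$, the absolute value of a dsh function is dsh. A psh metric on an ample bundle is a decreasing limit of smooth positive metrics \cite{BK07}.

\subsection{Aubin--Yau deformations}

\begin{lemma}\label{lem:AY}
Let $\eta$ be a K\"ahler form and $t>0$. Let $\varphi'$ be a smooth metric on an ample $\mathbb Q$-line bundle with $\tr_\eta\ddc\varphi'\leq an$. If $\rho$ is a smooth positive metric on the same bundle and
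\[
 (\ddc\rho)^n\geq e^{(\rho-\varphi')/t}\eta^n,
\]
then $e^{(\rho-\varphi')/t}\leq a^n$. There is a unique $\rho$ for which the displayed inequality is an equality.
\end{lemma}

\begin{proof}
At a maximum of $\rho-\varphi'$ we have $0<\ddc\rho\leq\ddc\varphi'$. Hence $(\ddc\rho)^n\leq a^n\eta^n$ there, by the arithmetic--geometric mean inequality. The last assertion is the theorem of Aubin and Yau \cite{Aub78,Yau78}.
\end{proof}

The next lemma absorbs an arbitrary dsh term into a psh weight.

\begin{lemma}\label{lem:absorb}
Let $w$ be a smooth positive metric of bounded degree on a bundle $L_w$ with $L_w-\frac12L$ ample, and let $f$ be a dsh metric. For every rational $m\geq C$ there is a psh metric $\psi\leq mw+f$ such that $\psi\geq mw+f-2$ outside a set of $(\ddc w)^n$-measure at most $\eps$.
\end{lemma}

\begin{proof}
Write $f=p-q$ and $\mu_w=(\ddc w)^n$. Choose a smooth positive $q'\geq q$ with $q'\leq q+1$ outside a set of $\mu_w$-measure $\eps/2$. We solve the equation of Lemma \ref{lem:AY} with $\eta=\ddc w$, $\varphi'=w-q'/m$, $t=1/m$ and $a=1$. Then $e^{m(\rho-\varphi')}\leq1$. Its integral against $\mu_w$ is the volume of the bundle of $\varphi'$, which is at least $\mu_w(X)-C/m$. So $m(\rho-\varphi')\geq-1$ outside a set of measure $C/m$, and we take $\psi=m\rho+p$.
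\end{proof}

By \eqref{eq:hyp}, the metric $\Psi:=\log\mu+\tau(\theta-\varphi)$ on $K_X$ satisfies $|\tr_\omega\ddc\Psi|\leq(n+1)d$. Let $t>0$ be small and rational. For a smooth semipositive metric $p$ of bounded degree, let $T(p)$ be the smooth positive solution $w$ of
\begin{equation}\label{eq:T}
 (\ddc w)^n=e^{(w-p-\varphi-t\Psi)/t}\mu.
\end{equation}
We write $\omega_w=\ddc w$ and $\mu_w=\omega_w^n$, and we set
\[
 u:=T(0),\qquad \nu:=\mu_u.
\]
We say that a property holds \emph{for most $x$} if it holds outside a set of $\nu$-measure at most $C_n\eps$, where $C_n$ depends only on $n$.

\begin{proposition}\label{prop:deform}
There is $t=t(n,d,\eps)$ for which the following hold.
\begin{enumerate}
\item We have $\nu\leq2\mu$ and $\int|\mu-\nu|\leq\eps$.
\item Let $w=T(p)$. Then $\Ric(\omega_w)\geq-t^{-1}\omega_w$, the metric $\log\mu_w$ is dsh, $w\geq u+p$ and $\mu_w\geq\nu$. For most $x$ we have $w\leq u+p+C$ and $\mu_w\leq C\nu$ at $x$.
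\item There is a metric $u'=T(\rho)$ such that $3\varphi-u-u'$ is a function satisfying
\[
 3\varphi-u-u'\geq t\log(\mu/\nu)-C\geq-C
\]
on $X$, and $(3\varphi-u-u')(x)\leq C$ for most $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Below, $C_1$ depends only on $n$ and $d$. Lemma \ref{lem:AY} with $\varphi'=\varphi+t\Psi$ gives $\nu\leq(1+C_1t)\mu$. Also $\nu(X)=((L+tK_X)^n)\geq\mu(X)-C_1t$. This proves (i) for small $t$.

Equation \eqref{eq:T} reads
\begin{equation}\label{eq:logmu}
 t\log\mu_w=w-p-(1-t\tau)\varphi-t\tau\theta.
\end{equation}
For $td\leq1$ this gives the first two claims of (ii). We have $\mu_w=e^{(w-u-p)/t}\nu$, and $\omega_w\geq\omega_u$ at a minimum of $w-u-p$. Hence $w\geq u+p$ and $\mu_w\geq\nu$. The upper bounds follow from $\mu_w(X)\leq C$ and Markov's inequality.

For (iii), let $\rho$ be the positive metric on $L-2tK_X$ with $(\ddc\rho)^n=e^{(\rho-\varphi+2t\Psi)/t}\mu$. As in (i), the function $\varphi-2t\Psi-\rho$ is bounded below on $X$ and bounded above for most $x$. The lower bound gives
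\[
 \mu_{u'}\geq c\,e^{(u'-2\varphi+t\Psi)/t}\mu.
\]
So $u'\leq2\varphi-t\Psi+C$ by Lemma \ref{lem:AY}. Since $t\log(\mu/\nu)=\varphi+t\Psi-u$, this is the first claim. Finally, $u'\geq u+\rho$ gives
\[
 3\varphi-u-u'\leq2t\log(\mu/\nu)+(\varphi-2t\Psi-\rho),
\]
and the right-hand side is bounded for most $x$.
\end{proof}

We fix this value of $t$ from now on.

\subsection{Analytic tools}
For metrics with Ricci curvature bounded below we use Bishop--Gromov comparison, the Cheng--Yau gradient estimate \cite{CY75}, and the following two facts \cite{SC92}. On a ball of bounded radius, a function $h\geq0$ with $\Delta h\geq-Ch$ is bounded on the half ball by $C$ times its average. If $|\Delta h|\leq Ch$, then $h$ satisfies the Harnack inequality on the half ball. None of these results needs a lower volume bound.

We use the Ohsawa--Takegoshi theorem in the following form.

\begin{theorem}[{\cite{OT87,Ohs88}}]\label{thm:OT}
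Let $M$ be a line bundle with a psh metric $\psi$ on a Stein manifold $Y$. Let $\xi$ be a holomorphic function with $d\xi\neq0$ along $Z=\{\xi=0\}$. For every holomorphic $M$-valued top form $f$ on $Z$ of finite norm, there is a holomorphic $M$-valued top form $\tilde f$ on $Y$, equal to $f\wedge d\xi$ along $Z$, with
\[
 \int_Y\frac{|\tilde f|^2e^{-\psi}}{(1+|\xi|^2)^2}\leq C\int_Z|f|^2e^{-\psi}.
\]
The constant is absolute.
\end{theorem}

\section{Logarithmic radii and twisted Bergman kernels}\label{sec:radii}

In this section we only use that $\log\nu$ is dsh and that $\nu(X)$ is bounded.

\subsection{Replacing a complex variable by a real one}
We regard a function on $\C^k\times\R^l$ as a function on $\C^k\times\C^l$ which is independent of the imaginary parts of the last $l$ variables. We write $\lambda$ for Lebesgue measure, and set $h_k=\sum_{i\leq k}\log(1+|z_i|^2)$ and $\Omega_k=\C^k\times\R^{n-k}$.

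\begin{definition}
A function on $\C^k\times\R^l$ is \emph{tame} if it is continuous, psh, $C$-Lipschitz in the real variables, and at most $Ch_k+O(1)$ on $\C^k\times\{0\}$. A density on $\Omega_k$ is \emph{admissible} if it equals $e^{p-q}$, where $p,q$ are tame and
\[
 p=Nh_k+O(1),\qquad q=(N+2)h_k+O(1)\qquad\text{on }\C^k\times\{0\}
\]
for a bounded integer $N\geq0$. No uniformity is required of the terms $O(1)$.
\end{definition}

In the next lemma we write points of $\Omega_k$ as $(b,z)$, where $z=z_k$, and points of $\Omega_{k-1}$ as $(b,\zeta)$, where $\zeta\in\R$.

\begin{lemma}\label{lem:step}
Let $g$ be an admissible density on $\Omega_k$, with $k\geq1$. There are an admissible density $g'$ on $\Omega_{k-1}$, a difference $U$ of two tame functions on $\Omega_k$, a tame function $\Theta$ on $\Omega_k\times\R$, and a continuous function $\delta\geq0$ on $\Omega_k$, $C$-Lipschitz in the real variables, such that:
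\begin{enumerate}
\item $\int g'\,d\lambda\leq C\int g\,d\lambda$;
\item $g(b,z)\leq Ce^{\delta-U}g'(b,U)$, where $\delta$ and $U$ are evaluated at $(b,z)$;
\item $\int_{\{z:\,|U(b,z)-\zeta|\leq1\}}e^{2\delta}\,d\lambda(z)\leq Ce^\zeta$ for all $(b,\zeta)$;
\item if $\zeta=U(b,z)$, then $y\mapsto\Theta(b,y,\zeta)-3\log(1+e^{-\zeta}|y-z|^2)$ differs from a subharmonic function on $\C$ by at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $g=e^{p-q}$ and $r=e^{\zeta/2}$. Let $p^\zeta(b,z)$ and $q^\zeta(b,z)$ be the averages of $p(b,\cdot)$ and $q(b,\cdot)$ over the disc $D(z,r)$. They are psh in $(b,z,\zeta)$. For fixed $b$, the functions $p$ and $q$ are, up to constants, logarithmic potentials of measures of bounded mass. Hence
\begin{equation}\label{eq:lip}
 p\leq p^\zeta,\qquad 0\leq\partial_\zeta p^\zeta\leq C,\qquad r|\nabla_zp^\zeta|\leq C,
\end{equation}
and likewise for $q$. The measure $\sigma=\ddc_zq$ has no atoms and has mass at least $2$. Moreover,
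\begin{equation}\label{eq:slope}
 \partial_\zeta q^\zeta=\int_{D(z,r)}\Bigl(1-\frac{|y-z|^2}{r^2}\Bigr)d\sigma(y),\qquad
 \ddc_zq^\zeta=\frac{\sigma(D(z,r))}{\pi r^2}\,d\lambda.
\end{equation}
We call a disc \emph{heavy} if its $\sigma$-mass is at least $1/8$.

\emph{Step 1: the radius.} For $s\in\{1/8,1/4\}$, the function $q_s=\inf_\zeta(q^\zeta-s\zeta)$ is tame by Kiselman's minimum principle \cite{Kis78}. We set
\[
 U=8(q_{1/8}-q_{1/4}),\qquad\delta=q^U-q,\qquad\Theta=96\,q^{\zeta+\log4}.
\]
If the infimum defining $q_s$ is attained at $\zeta_s$, then $\zeta_{1/8}\leq U\leq\zeta_{1/4}$. By convexity, $\partial_\zeta q^\zeta\in[1/8,1/4]$ at $\zeta=U$. So for $r=e^{U/2}$, formula \eqref{eq:slope} gives
\begin{equation}\label{eq:heavy}
 \sigma(D(z,r))\geq1/8,\qquad\sigma(D(z,r/2))\leq1/3.
\end{equation}

On any heavy disc $D(z,e^{\zeta/2})$, the measure $\ddc_y\Theta(b,y,\zeta)$ dominates three times the normalised area measure. The potential of that normalised measure is $\log(1+e^{-\zeta}|y-z|^2)$, up to a constant and a bounded error. So the conclusion of (iv) holds for every heavy disc, and in particular for $\zeta=U(b,z)$.

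\emph{Step 2: the centres.} Fix $b$. The radii of heavy discs have a positive infimum. We choose disjoint heavy discs successively, each with radius at most twice the infimum of the radii still available. The process stops after a bounded number of steps. If $y_1,\ldots,y_l$ are the chosen centres, then
\begin{equation}\label{eq:centres}
 D(z,r)\text{ heavy}\quad\Longrightarrow\quad|z-y_i|\leq3r\text{ for some }i.
\end{equation}
Therefore $\{|U-\zeta|\leq1\}$ is covered by boundedly many discs $D(z,r/4)$, with $z$ in this set and $r=e^{U(b,z)/2}$. At a point $y$ of the set lying in such a disc,
\[
 \delta(b,y)\leq C+\int_{D(z,r/2)}\log\frac{r^2}{|y-y'|^2}\,d\sigma(y').
\]
Now \eqref{eq:heavy}, Jensen's inequality and the local integrability of $|y|^{-4/3}$ give (iii).

\emph{Step 3: the new density.} Put $a(z,\zeta)=p^\zeta-q^\zeta+\zeta$. Consider the Hilbert spaces $V_1\subset V_2$ of polynomials in $z$ with the finite norms
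\[
 \|s\|_1^2=\int_\C|s|^2e^{-p^\zeta-\Theta}d\lambda,\qquad
 \|s\|_2^2=\int_\C|s|^2e^{\zeta-q^\zeta-\Theta}d\lambda.
\]
The underlying vector spaces have bounded dimension and do not depend on $(b,\zeta)$. Let $g'(b,\zeta)$ be the squared Hilbert--Schmidt norm of the inclusion $V_1\to V_2$.

By Berndtsson's theorem \cite{Bern06,Bern09}, the dual norms are Griffiths seminegative in $(b,\zeta)$: the logarithm of the norm of any local holomorphic section of $V_i^*$ is psh. This property passes to tensor and exterior products. Hence $q'=-\log\det\|\cdot\|_2^2$ is psh. The inclusion is a constant section of
\[
 V_1^*\otimes V_2=V_1^*\otimes\Lambda^{\dim V_2-1}V_2^*\otimes\det V_2,
\]
so $p'=\log g'+q'$ is psh as well. The Lipschitz and growth conditions on $p',q'$ follow from those on the two weights. Thus $g'$ is admissible.

The ratio of the two integrands is $e^a$, so
\begin{equation}\label{eq:upper}
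 g'(b,\zeta)\leq C\sup_ze^{a(z,\zeta)}.
\end{equation}
Suppose that $D(z,r)$ is heavy. By Step 1 and Theorem \ref{thm:OT}, there is $s\in V_1$ with $s(z)=1$ and $\|s\|_1^2\leq Cr^2e^{-(p^\zeta+\Theta)(z)}$. By \eqref{eq:lip} and the submean inequality on $D(z,r)$, we have $\|s\|_2^2\geq cr^2e^{\zeta-(q^\zeta+\Theta)(z)}$. Hence $g'(b,\zeta)\geq ce^{a(z,\zeta)}$. Since $p-q\leq a(z,U)+\delta-U$, this proves (ii).

\emph{Step 4: the total mass.} Given $(z,\zeta)$, let $\zeta^*$ be the infimum of those $\zeta'\geq\zeta$ for which $D(z,e^{\zeta'/2})$ is heavy. By \eqref{eq:lip} and \eqref{eq:slope}, we have $\partial_\zeta a\geq1/2$ between $\zeta$ and $\zeta^*$. Together with \eqref{eq:lip} and \eqref{eq:centres}, this gives
\[
 a(z,\zeta)\leq a(y_i,\zeta^*)-\tfrac12(\zeta^*-\zeta)+C
\]
for some $i$. As $a$ is $C$-Lipschitz in $\zeta$, inequality \eqref{eq:upper} yields
\[
 g'(b,\zeta)\leq C\sum_i\int_\zeta^\infty e^{a(y_i,\zeta')-(\zeta'-\zeta)/2}d\zeta'.
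\]
The averages of $p$ and $q$ over a disc and over its boundary differ by a bounded amount. By Jensen's inequality, $e^{a(y_i,\zeta)}$ is therefore at most $Cr^2$ times the average of $g$ over the circle $|z-y_i|=r$. Integrating in polar coordinates gives $\int g'(b,\zeta)\,d\zeta\leq C\int g(b,z)\,d\lambda(z)$, which proves (i).
\end{proof}

\subsection{The real variables}

\begin{lemma}\label{lem:convex}
Let $g$ be an admissible density on $\R^n$ with bounded integral. There is a $C$-Lipschitz convex function $\Theta_0$ with the following property. For every $\zeta^0\in\R^n$ there are an affine function $l$ with $l(\zeta^0)=\Theta_0(\zeta^0)$ and vectors $v_1,\ldots,v_n$ such that
\[
 \Theta_0(\zeta)\geq l(\zeta)+\sum_i|v_i\cdot(\zeta-\zeta^0)|-1,\qquad\det(v_1,\ldots,v_n)^2\geq c\,g(\zeta^0).
\]
\end{lemma}

\begin{proof}
Write $g=e^{p-q}$. By \cite{McC95} there is a convex function $\Theta'$ whose gradient transports $g\,d\lambda$ to Lebesgue measure on a ball of bounded radius. We set $\Theta_0=\Theta'+p+q$. Its real Monge--Amp\`ere measure is at least $g\,d\lambda$.

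After translating and subtracting an affine function, we may assume that $\zeta^0=0$ and $\Theta_0\geq0=\Theta_0(0)$. Consider the convex sets
\[
 A=\{y:\Theta_0(y)+\Theta_0(-y)\leq1\},\qquad
 \Sigma=\{\kappa:\Theta_0(y)\geq\kappa\cdot y-1\text{ for all }y\}.
\]
For $y\in A$ we have $g(y)g(-y)\geq e^{-1}g(0)^2$. Every subgradient $\kappa$ of $\Theta_0$ at a point $y\in\frac12A$ satisfies $\kappa\cdot y\leq\Theta_0(2y)\leq1$, and so lies in $\Sigma$. Hence
\[
 \lambda(\Sigma)\geq\int_{A/2}g\,d\lambda\geq c\,\lambda(A)g(0).
\]
In particular, $A$ has finite volume.

On the other hand, $\Sigma$ contains the polar of $A'=\{\Theta_0\leq1\}$, and $A'\cap(-A')\subset2A$. So $\Sigma-\Sigma$ contains half the polar of $A$. The Rogers--Shephard inequality and John's theorem give $\lambda(\Sigma)\geq c/\lambda(A)$. Multiplying the two bounds, we obtain $\lambda(\Sigma)^2\geq cg(0)$.

By John's theorem, $\Sigma$ contains a parallelepiped $\kappa_0+\sum_i[-1,1]v_i$ of comparable volume. We take $l(\zeta)=\kappa_0\cdot\zeta$.
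\end{proof}

\subsection{The averaged Bergman kernel}
The \emph{Wronskian} of $k+1$ sections of a line bundle on a $k$-fold is the determinant of their $1$-jets.

\begin{proposition}\label{prop:bergman}
There are a bounded integer $N$, dsh functions $U=(U_1,\ldots,U_n)$ on $X$, a dsh metric $\Theta_*$ on $NL$, and metrics $\Theta^\kappa$ on $NL$, indexed by $\kappa\in Q=[-N,N]^n$, with the following properties.
\begin{enumerate}
\item Each $\Theta^\kappa$ is psh or identically $-\infty$, and $\Theta^\kappa\leq\Theta_*-\kappa\cdot U+C$.
\item The following holds for most $x$. Let $M$ be a line bundle, and let $\psi$ be a psh metric on $M-NL$ with $\psi(x)>-\infty$. Then there are measurable families $s^j_\kappa\in H^0(X,K_X+M)$, for $0\leq j\leq2n$, with
\[
 \int_Q\int_X|s^j_\kappa|^2e^{-\psi-\Theta^\kappa}\,d\kappa\leq C,
\]
such that the sections $\sigma^j=\int_Qs_\kappa^je^{\kappa\cdot\zeta/2}d\kappa$ on $X\times\C^n$ satisfy
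\[
 |\sigma^0|\geq c,\qquad|\mathrm{Wronskian}(\sigma^0,\ldots,\sigma^{2n})|\geq c\qquad\text{at }(x,U(x)).
\]
Here lengths are measured using the metric $\log\nu+\psi+\Theta_*$ on $K_X+M$ and the volume form $\nu\wedge d\lambda(\zeta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an admissible density.} General sections of $L$ define a finite morphism $\pi:X\to\mathbb P^n$ of degree at most $d$. On the Stein manifold $X^0=\pi^{-1}(\C^n)$ we have $\nu=e^{P-P'}\pi^*d\lambda$. Here $P,P'$ are psh metrics on a bounded multiple of $L$, and the Jacobian of $\pi$ is included in $P'$. If $x_1,x_2,\ldots$ are the preimages of a point of $\C^n$, we put
\[
 \bar q=\sum_iP'(x_i),\qquad\bar p=\max_i\Bigl(P(x_i)+\sum_{j\neq i}P'(x_j)\Bigr).
\]
These are psh functions on $\C^n$, at most $N_0h_n+O(1)$ for a bounded integer $N_0$. The function $e^{\bar p-\bar q}$ is the largest density of $\nu$ over the fibre, so its integral is at most $\nu(X)$.

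Let $q$ be the maximum of a mollification of $\bar q$ and $(N_0+3)h_n-A$. For a fine mollification and large $A$, we have $q\leq\bar q+1$ at $\pi(x)$ for most $x$. Next let $p$ be the maximum of a mollification of $\bar p$ and $(N_0+1)h_n-A'$. By dominated convergence we can arrange that $\int e^{p-q}d\lambda\leq2\nu(X)$. Then $g_n=e^{p-q}$ is admissible, and $\nu\leq C\pi^*(g_n\,d\lambda)$ at $x$ for most $x$.

\emph{Step 2: the radii.} We apply Lemma \ref{lem:step} for $k=n,\ldots,1$. This gives densities $g_{k-1}=g_k'$ and functions $U_k,\Theta_k,\delta_k$, where the real variable $\zeta_k$ replaces $z_k$. We have $\int g_0\leq C$. Put $\hat g_0=H_0=g_0$ and
\[
 \hat g_k(b,z)=e^{-U_k}\hat g_{k-1}(b,U_k),\qquad H_k(b,z)=e^{2\delta_k-U_k}H_{k-1}(b,U_k).
\]
Each $\log H_k$ is $C$-Lipschitz in the real variables, so Lemma \ref{lem:step}(iii) gives $\int H_k\leq C\int H_{k-1}$. Lemma \ref{lem:step}(ii) gives $g_k^2\leq CH_k\hat g_k$ by induction. Hence $\int(g_n/\hat g_n)g_n\,d\lambda\leq C$.

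By successively substituting $\zeta_j=U_j$, we now regard each $U_k$ as a function on $\C^n$, and hence on $X^0$. Markov's inequality and Step 1 show that
\begin{equation}\label{eq:density}
 \nu\leq C\,g_0(U)\,e^{-U_1-\cdots-U_n}\,\pi^*d\lambda\qquad\text{at $x$, for most $x$.}
\end{equation}

Let $\Theta_0$ be given by Lemma \ref{lem:convex} for $g_0$. We put $\Theta=\sum_{k=0}^n\Theta_k$, which is a tame function on $\C^n\times\R^n$, and define
\[
 \Theta_*(x)=\Theta(\pi(x),U(x)),\qquad e^{-\Theta^\kappa(x)}=\int_{\R^n}e^{\kappa\cdot\zeta-\Theta(\pi(x),\zeta)}d\zeta.
\]
Let $N$ bound the growth and the Lipschitz constant of $\Theta$.

If $P(z,\zeta)$ is tame, then $P(z,\zeta^+-\zeta^-)+C\sum_i(\zeta_i^++\zeta_i^-)$ is psh and nondecreasing in each $\zeta_i^\pm$. It therefore remains tame when tame functions are substituted for the $\zeta_i^\pm$. By induction, $U_k$ and $\Theta_*$ are differences of tame functions on $\C^n$, and so are dsh on $X$. The function $\Theta^\kappa$ is psh or identically $-\infty$ by \cite{Bern98}, and its growth makes it a metric on $NL$. Restricting the integral to $|\zeta-U|\leq1$ proves (i).

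\emph{Step 3: extension.} Take $x\in X^0$ satisfying \eqref{eq:density}, and put $z^0=\pi(x)$ and $\zeta^0=U(x)$. By Sard's theorem we may assume that $(z^0_1,\ldots,z^0_k)$ is a regular value of $X^0\to\C^k$ for every $k$. Let $l,v_i$ be given by Lemma \ref{lem:convex}. On $Y=X^0\times\C^n$ we define
\[
 \xi_{n+1-k}=e^{-\zeta^0_k/2}(z_k-z_k^0),\qquad\xi_{n+k}=v_k\cdot(\zeta-\zeta^0)\qquad(1\leq k\leq n),
\]
and $Y_j=\{\xi_{j+1}=\cdots=\xi_{2n}=0\}$. By \eqref{eq:density} and Lemma \ref{lem:convex},
\begin{equation}\label{eq:dxi}
 |d\xi_1\wedge\cdots\wedge d\xi_{2n}|^2\geq c\,\nu\wedge d\lambda(\zeta)\qquad\text{at }(x,\zeta^0).
\end{equation}

Let $\tilde\Theta$ be obtained from $\Theta$ by replacing the summand $\Theta_0$ with
\[
 l(\mathrm{Re}\,\zeta)+\sum_{j>n}\Bigl(\log\Bigl|\frac{\sinh(\xi_j/6)}{\xi_j/6}\Bigr|^6+3\log(1+|\xi_j|^2)\Bigr).
\]
The $j$-th term is at most $|\mathrm{Re}\,\xi_j|+C$. So $\tilde\Theta\leq\Theta+C$, and $\tilde\Theta=\Theta$ at $(x,\zeta^0)$.

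On $Y_j$, the function $\tilde\Theta-3\log(1+|\xi_j|^2)$ is psh up to a bounded error. This is clear for $j>n$. For $j=n+1-k$, the restriction of $\Theta_k$ to $Y_j$ depends only on $z_k$, and the claim is Lemma \ref{lem:step}(iv). By Theorem \ref{thm:OT}, a top form $f$ on $Y_{j-1}$ thus has an extension $\tilde f$ to $Y_j$ such that both $\tilde f$ and $\xi_j\tilde f$ have norm at most $C\|f\|$ for the weight $\psi+\tilde\Theta$.

On the finite set $Y_0$, take a section of $M$ which has unit length at $(x,\zeta^0)$ and vanishes at the other points. Extending it successively to $Y$ gives $\sigma^0$. To define $\sigma^j$, we multiply its extension to $Y_j$ by $\xi_j$ and then extend successively to $Y$. All these forms have bounded norm for the weight $\psi+\Theta$. In the coordinates $\xi$, their $1$-jets at $(x,\zeta^0)$ form a triangular matrix with unit diagonal. Together with \eqref{eq:dxi}, this gives the two lower bounds in (ii).

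\emph{Step 4: Fourier transform.} The weight $\psi+\Theta$ is independent of $\mathrm{Im}\,\zeta$. By the Paley--Wiener theorem for tubes, $\sigma^j=\int s^j_\kappa e^{\kappa\cdot\zeta/2}d\kappa$ with $s^j_\kappa$ holomorphic on $X^0$. By Plancherel's formula, the squared norm of $\sigma^j$ is a dimensional constant times $\int\!\int_{X^0}|s^j_\kappa|^2e^{-\psi-\Theta^\kappa}d\kappa$. For $\kappa\notin Q$ we have $\Theta^\kappa\equiv-\infty$, so only $\kappa\in Q$ contributes. The $s^j_\kappa$ are square integrable for a psh metric on $M$, and hence extend to $X$.
\end{proof}

\section{Peak sections with real exponents}\label{sec:peak}

\subsection{A finite family of deformations}\label{sec:family}
Write $U_i=U_i^+-U_i^-$, where $U_i^\pm$ are psh metrics on a bounded multiple of $L$. Choose smooth positive metrics $p_i^\pm$ with $|p_i^\pm-U_i^\pm|\leq1$ for most $x$. We put
\[
 w_i^\pm=T(p_i^\pm),\qquad W_i=w_i^+-w_i^-,\qquad E=\sum_i|W_i-U_i|.
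\]
The function $E$ is dsh, and $E(x)\leq C$ for most $x$ by Proposition \ref{prop:deform}(ii).

Let $\cW$ be the list of the $2n+2$ metrics $u,u',w_i^\pm$. Fix a bounded, sufficiently divisible integer $k>N$. For $\kappa\in Q$, define
\[
 \chi_\kappa=\theta+k\sum_{w\in\cW}w+\kappa\cdot W=\theta+\sum_{w\in\cW}k_w(\kappa)\,w.
\]
The coefficients $k_w(\kappa)$ lie in $[1,2k]$. Thus the $\chi_\kappa$ are smooth positive metrics on a line bundle which is independent of $\kappa$.

Let $m$ be a sufficiently large and divisible integer. Each condition imposed on it below has the form $m\geq C$ with $C$ independent of $m$, so $m$ is bounded.

Fix $w\in\cW$. Let $K_X+M$ be the line bundle of $mw-\chi_\kappa$, and put $H=H^0(X,K_X+M)$. Let $\rho_\kappa-\frac m2w$ be the largest psh metric below the smooth metric $\frac m2w-\chi_\kappa-\log\mu_w$. Then $\rho_\kappa$ is a continuous metric on $M$ \cite{Ber09}, which depends continuously on $\kappa$. For $s\in H$ we set
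\[
 |s|_\kappa^2=|s|^2e^{\chi_\kappa-mw},\qquad
 \|s\|_\kappa^2=\int_X|s|^2e^{-\rho_\kappa}.
\]
Note that $|s|_\kappa^2\,\mu_w\leq|s|^2e^{-\rho_\kappa}$ as measures.

By Lemma \ref{lem:absorb} and $\mu_w\geq\nu$, there is a psh metric
\[
 \psi_0\leq\tfrac m2w-\chi_0-\log\mu_w-\Theta_*-NE
\]
for which the two sides differ by at most $2$ for most $x$. Put $\psi=\frac m2w+\psi_0$. Proposition \ref{prop:bergman}(i) gives $\psi_0+\Theta^\kappa\leq\frac m2w-\chi_\kappa-\log\mu_w+C$. Hence $\psi+\Theta^\kappa\leq\rho_\kappa+C$, and the families of Proposition \ref{prop:bergman}(ii) for this $\psi$ satisfy
\begin{equation}\label{eq:norms}
 \int_Q\|s^j_\kappa\|_\kappa^2\,d\kappa\leq C.
\end{equation}
Moreover, for most $x$,
\begin{equation}\label{eq:pointnorm}
 |(\log\nu+\psi+\Theta_*)-(mw-\chi_0)|+|W-U|\leq C\qquad\text{at }x.
\end{equation}

\subsection{From averaged bounds to peaks}
We keep $w$ fixed. Let $d_x$ be the distance from $x$ for the metric $m\omega_w$, let $B_x$ be the corresponding unit ball, and let $V_x=\mu_w(B_x)$. The number $V_x$ may be arbitrarily small.

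Let $P_\kappa$ be the orthogonal projection from $L^2(e^{-\rho_\kappa})$ onto $H$. There is $a>0$, depending only on $n$, such that
\begin{equation}\label{eq:agmon}
 \|e^{2ad_x}P_\kappa e^{-2ad_x}\|\leq C.
\end{equation}
This is the standard decay estimate; compare \cite{Del98}. Indeed, by uniform approximation we may assume that $\rho_\kappa$ is smooth with curvature at least $\frac m2\omega_w$. Then $\bar\partial^*\bar\partial$ on $M$-valued top forms has a spectral gap of definite size above $0$. Conjugating by $e^{2ad_x}$ changes its quadratic form by a relatively bounded perturbation of size $O(a)$. So the Riesz projection around $0$ stays bounded.

The Ricci curvature of $m\omega_w$ is at least $-1/(tm)$. For large $m$, Bishop--Gromov comparison therefore gives
\begin{equation}\label{eq:volumes}
 V_y\geq ce^{-ad_x(y)}V_x,\qquad\int e^{-2ad_x}\mu_w\leq CV_x,\qquad\int\frac{e^{-2ad_x(y)}}{V_x}\,\mu_w(dx)\leq C.
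\end{equation}
Since $\chi_\kappa$ is psh, $\Delta_{m\omega_w}|s|_\kappa^2\geq-n|s|_\kappa^2$. Hence
\begin{equation}\label{eq:mean}
 \sup_{\frac12B_y}|s|_\kappa^2\leq\frac C{V_y}\int_{B_y}|s|^2e^{-\rho_\kappa}.
\end{equation}

Let $b_x(\kappa)$ be the squared Hilbert--Schmidt norm of $e^{-ad_x}P_\kappa$. It is the integral of $e^{-2ad_x}$ against a measure of mass $\dim H\leq C$ which does not depend on $x$. By the last inequality in \eqref{eq:volumes} and Markov's inequality,
\begin{equation}\label{eq:trace}
 \int_Qb_x(\kappa)\,d\kappa\leq CV_x\qquad\text{for most }x.
\end{equation}

We call a continuous family $(\Lambda_\kappa)_{\kappa\in Q}$ of linear functionals on $H$ \emph{local at $x$} if
\[
 |\Lambda_\kappa(s)|^2\leq\frac C{V_x}\int_{B_x}|s|^2e^{-\rho_\kappa}.
\]
We write $\|\Lambda_\kappa\|$ for the norm dual to $\|\cdot\|_\kappa$.

\begin{lemma}\label{lem:peak}
Suppose that \eqref{eq:trace} holds at $x$ and that $(\Lambda_\kappa)$ is local at $x$. Then $\int_Q\|\Lambda_\kappa\|^2d\kappa\leq C$. If $\int_Q\|\Lambda_\kappa\|^2d\kappa\geq c$, then there are $\kappa\in Q$ and $s\in H$ such that
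\[
 |\Lambda_\kappa(s)|\geq c',\qquad|s|_\kappa^2\leq e^{-ad_x}\ \text{ on }X.
\]
\end{lemma}

\begin{proof}
Summing over an orthonormal basis gives $\|\Lambda_\kappa\|^2\leq Cb_x(\kappa)/V_x$. This proves the first claim.

Let $s_\kappa\in H$ represent $\Lambda_\kappa$. By locality and the Hahn--Banach theorem, $s_\kappa$ is the projection of an $L^2$ section supported in $B_x$ with squared norm at most $C/V_x$. So \eqref{eq:agmon} gives
\begin{equation}\label{eq:decay}
 \|e^{2ad_x}s_\kappa\|_\kappa^2\leq C/V_x.
\end{equation}
Writing $s_\kappa=(P_\kappa e^{-ad_x})(e^{ad_x}s_\kappa)$ and using the Cauchy--Schwarz inequality, we find
\[
 \|s_\kappa\|_\kappa^2\leq b_x(\kappa)\|e^{ad_x}s_\kappa\|_\kappa^2\leq Cb_x(\kappa)V_x^{-1/2}\|s_\kappa\|_\kappa.
\]
We integrate over $Q$ and use \eqref{eq:trace}. This gives $c\leq CV_x^{1/2}\sup_\kappa\|s_\kappa\|_\kappa$. Hence for some $\kappa$,
\[
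 \Lambda_\kappa(s_\kappa)=\|s_\kappa\|_\kappa^2\geq c/V_x.
\]
By \eqref{eq:mean}, \eqref{eq:decay} and \eqref{eq:volumes}, we also have $|s_\kappa|_\kappa^2\leq CV_x^{-2}e^{-ad_x}$ on $X$. We take $s=cV_xs_\kappa$.
\end{proof}

\subsection{Eliminating the twists}
From now on $d_x$, $B_x$ and $V_x$ refer to $w=u$, and $B_u(x,r)$ denotes a ball for $\omega_u$. Given $x$, we choose $e_x\in H^0(X,L)$ with $\log|e_x|^2\leq\theta$ and equality at $x$.

\begin{proposition}\label{prop:touch}
For most $x$ there are a hypersurface $D\subset X$ and psh metrics $\ell_w$, on the bundles of the metrics $w\in\cW$, with the following properties. Each $\ddc\ell_w$ is an $\R$-divisor with support $D$ and coefficients at least $m^{-2}$. The function $\gamma=u-\ell_u$ satisfies
\[
 0\leq w-\ell_w\leq C\gamma,\qquad0\leq\theta-\log|e_x|^2\leq C\gamma,\qquad\gamma\geq c\,d_x,\qquad\gamma(x)\leq C.
\]
Moreover, $e^{-m^2\gamma}$ is $C$-Lipschitz for $\omega_u$.
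\end{proposition}

\begin{proof}
Fix $w\in\cW$. Evaluation at $x$, normalised by $|\cdot|_\kappa$, is local by \eqref{eq:mean}. The bound $|\sigma^0|\geq c$, together with \eqref{eq:norms}, \eqref{eq:pointnorm} and the Cauchy--Schwarz inequality, gives the lower bound required in Lemma \ref{lem:peak}. Let $\kappa^w$ and $s_w$ be given by that lemma, and put $k_{ww'}=k_{w'}(\kappa^w)$. The function
\[
 G_w:=\log|e_xs_w|^2+\sum_{w'}k_{ww'}w'-mw=\log|s_w|^2_{\kappa^w}-(\theta-\log|e_x|^2)
\]
satisfies $G_w\leq-(\theta-\log|e_x|^2)\leq0$ and $G_w(x)\geq-C$. Also $G_u\leq-ad_x$.

The matrix $\mathbf k=(k_{ww'})$ has entries in $[1,2k]$. For large $m$, the entries $c_{ww'}$ of
\[
 (m-\mathbf k)^{-1}=\sum_{j\geq0}m^{-j-1}\mathbf k^j
\]
lie in $[m^{-2},1]$. We set
\[
 \ell_w:=w+\sum_{w'}c_{ww'}G_{w'}=\sum_{w'}c_{ww'}\log|e_xs_{w'}|^2.
\]
Each $w-\ell_w$ is comparable to $\sum_{w'}|G_{w'}|$, which gives the displayed inequalities.

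Locally on $X\setminus D$, the function $e^{-m^2\gamma}$ is the length of a holomorphic section $\sigma$ of a bundle with curvature $2m^2\omega_u$. We have $|\sigma|\leq1$. The function $|\nabla\sigma|$ is single valued. It tends to $0$ along $D$, since $\sigma$ vanishes there to order at least $2$. The Bochner formula and the Ricci lower bound give
\[
 \Delta_{\omega_u}|\nabla\sigma|^2\geq-C|\nabla\sigma|^2,\qquad\Delta_{\omega_u}|\sigma|^2\geq|\nabla\sigma|^2-C.
\]
The maximum principle for $|\nabla\sigma|^2+(C+1)|\sigma|^2$ now bounds $|\nabla\sigma|$.
\end{proof}

In particular, there is $r\geq c$ such that $\gamma\leq C$ on $B_u(x,2r)$ and $B_u(x,2r)\subset\frac12B_x$.

\subsection{Multivalued coordinates}
By a \emph{unitary function} we mean a multivalued holomorphic function whose modulus is single valued. Two of its branches differ by a constant factor of modulus one. The Cheng--Yau estimate applies to such a function on a ball, after passing to the universal cover of the ball.

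\begin{proposition}\label{prop:coordinates}
For most $x$ there are unitary functions $f_1,\ldots,f_n$ on $X\setminus D$ such that
\[
 |f_i|^2\leq e^{m\gamma},\qquad|df_i|_{\omega_u}\leq Ce^{C\gamma},\qquad|df_1\wedge\cdots\wedge df_n|_{\omega_u}(x)\geq c.
\]
Each $df_i/f_i$ is a meromorphic $1$-form on $X$.
\end{proposition}

\begin{proof}
We take $w=u$ in Section \ref{sec:family}. In local frames near $x$, write $\ell_{w'}=\mathrm{Re}\,h_{w'}$ with $h_{w'}$ holomorphic and real at $x$. For $s\in H$, put
\[
 f_\kappa(s)=e_x\,s\,\exp\tfrac12\Bigl(\sum_{w'}k_{w'}(\kappa)h_{w'}-mh_u\Bigr).
\]
This continues to a unitary function on $X\setminus D$. It is a product of real powers of sections, and
\begin{equation}\label{eq:modulus}
 |f_\kappa(s)|^2=|s|_\kappa^2\exp\Bigl(m\gamma-(\theta-\log|e_x|^2)-\sum_{w'}k_{w'}(\kappa)(w'-\ell_{w'})\Bigr).
\end{equation}
The exponent is bounded on $B_u(x,2r)$. By \eqref{eq:mean} and the gradient estimate, the $2n+1$ components of
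\[
 J_\kappa(s)=\bigl(f_\kappa(s),\ df_\kappa(s),\ \tfrac12\kappa f_\kappa(s)\bigr)(x)
\]
in an $\omega_u$-unitary frame are local at $x$.

Let $h=(h_{w_i^+}-h_{w_i^-})_i$. The real vector $\eta=U(x)-h(x)$ is bounded, by \eqref{eq:pointnorm} and Proposition \ref{prop:touch}. Near $(x,U(x))$ we make the unimodular change of variables $\zeta=h+\eta+\zeta'$. We also multiply all the $\sigma^j$ by the common factor $f_0(s)/s$. This turns $\sigma^j$ into the function
\[
 \int_Qf_\kappa(s^j_\kappa)\,e^{\kappa\cdot(\eta+\zeta')/2}d\kappa,
\]
whose $1$-jet at $(x,0)$ is $\int_Qe^{\kappa\cdot\eta/2}J_\kappa(s^j_\kappa)\,d\kappa$.

These $2n+1$ vectors are bounded, by \eqref{eq:norms} and the first claim of Lemma \ref{lem:peak}. Their determinant has modulus at least $c$, by Proposition \ref{prop:bergman}(ii) and \eqref{eq:pointnorm}. So the matrix they form has bounded inverse. Consequently, for every unit vector $\xi\in T_xX$, the functionals $\Lambda_\kappa(s)=df_\kappa(s)(\xi)$ satisfy $\int_Q\|\Lambda_\kappa\|^2d\kappa\geq c$.

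Lemma \ref{lem:peak} and \eqref{eq:modulus} now give a unitary function $f$ with $|f|^2\leq e^{m\gamma}$ and $|df(\xi)|\geq c$. We choose $f_1,\ldots,f_n$ successively, taking $\xi$ in the common kernel of the previous differentials. This gives the first and third inequalities.

By the Lipschitz bound in Proposition \ref{prop:touch}, we have $\gamma\leq\gamma(y)+1$ on $B_u(y,ce^{-m^2\gamma(y)})$. The gradient estimate on this ball gives the second inequality.
\end{proof}

\section{Regularity of the original metric}\label{sec:regularity}

We fix a point $x$ for which the conclusions of Propositions \ref{prop:deform}(iii), \ref{prop:touch} and \ref{prop:coordinates} hold. We impose one more condition. Let $h>0$ solve $h-\Delta_{\omega_u}h=\tr_{\omega_u}\omega$ on $X$. Then $\int h\,\nu=n\int\omega\wedge\omega_u^{n-1}\leq C$. So $h(x)\leq C$ for most $x$, and we assume this as well.

\subsection{The local potential and the chart}
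Put $\ell=\frac13(\ell_u+\ell_{u'})$, which is a psh metric on $L$, and $\phi=\varphi-\ell$. Then $\omega=\ddc\phi$ on $X\setminus D$.

\begin{proposition}\label{prop:potential}
We have $\phi\geq\gamma/3-C$ on $X$. On $B_u(x,r)$ we have $\phi\leq C$ and $c\nu\leq\mu\leq C\nu$.
\end{proposition}

\begin{proof}
We have
\[
 3\phi=(3\varphi-u-u')+\gamma+(u'-\ell_{u'}).
\]
Propositions \ref{prop:deform} and \ref{prop:touch} give the first claim. They also give $\phi(x)\leq C$ and $-C\leq t\log(\mu/\nu)\leq3\phi+C$.

Choose $C$ with $\phi+C\geq0$. On $B_u(x,2r)$ we have $\Delta_{\omega_u}(\phi+C+h)=h$, and $0\leq h\leq\phi+C+h$. The Harnack inequality for $\phi+C+h$ bounds $\phi$ on $B_u(x,r)$, and the remaining claims follow.
\end{proof}

\begin{lemma}\label{lem:chart}
A branch of $f=(f_1,\ldots,f_n)$ at $x$ has a holomorphic inverse $\Phi:\mathbb B\to B_u(x,r/10)$, defined on a Euclidean ball $\mathbb B$ of radius $c$ about $z=f(x)$, such that
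\[
 c\,\omega_\euc\leq\Phi^*\omega_u\leq C\omega_\euc.
\]
Every point of $X$ has at most $C/V_x$ preimages under $\Phi$.
\end{lemma}

\begin{proof}
On $B_u(x,r)$, the metrics $u,\varphi,\theta$ differ by bounded functions from the pluriharmonic metrics $\ell_u,\ell,\log|e_x|^2$. By \eqref{eq:logmu}, $\log\nu$ also differs from a pluriharmonic metric by a bounded function. Hence $|df_1\wedge\cdots\wedge df_n|_{\omega_u}$ is comparable to the modulus of a unitary function on this ball. That function is bounded, and its modulus at $x$ is at least $c$. By the gradient estimate, its modulus is bounded below on a smaller ball of definite radius.

Since $|df|_{\omega_u}\leq C$, the forms $f^*\omega_\euc$ and $\omega_u$ are uniformly equivalent on this smaller ball. Lifting radial segments gives the inverse $\Phi$.

The lift of $\Phi$ to the universal cover of $B_u(x,r)$ is injective, because $f$ is single valued there. We may assume that its image lies within distance $r/10$ of a lift $\tilde x$ of $x$. If $y$ has $l$ preimages, then the ball of radius $r/5$ about $\tilde x$ covers $B_u(y,r/10)$ at least $l$ times. By Bishop--Gromov comparison, the first ball has bounded volume and the second has volume at least $cV_x$. So $l\leq C/V_x$.
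\end{proof}

\subsection{The integral Laplacian estimate}
We now adapt the global integral estimate of Chen--Cheng \cite{CC21a}. The form
\[
 \beta=\frac1{6m}\ddc\log(1+|f|^2)
\]
is single valued. Outside a hypersurface $Z\supset D$, it is a K\"ahler form of constant, bounded holomorphic sectional curvature. On $X\setminus Z$ we set
\[
 \phi'=\phi-\frac1{6m}\log(1+|f|^2),\qquad F=\log\frac{\omega^n}{\beta^n},\qquad A=\tr_\beta\omega,\qquad A'=\tr_\omega\beta.
\]
Then $\omega=\beta+\ddc\phi'$. By Propositions \ref{prop:coordinates} and \ref{prop:potential},
\begin{equation}\label{eq:barrier}
 \phi'\geq\gamma/6-C,\qquad\beta\leq Ce^{C\gamma}\omega_u.
\end{equation}
We will use the elementary inequalities
\begin{equation}\label{eq:elementary}
 A^{-1}\leq A',\qquad e^{-F}\leq(A')^n,\qquad A\leq e^F(A')^{n-1}.
\end{equation}

\begin{proposition}\label{prop:Lp}
For every $p\geq2$ we have $\int_{\mathbb B}(\tr_{\omega_\euc}\Phi^*\omega)^p\,d\lambda\leq C(n,d,\eps,p)$.
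\end{proposition}

\begin{proof}
In this proof, constants may also depend on $p$. For a large constant $K$, put
\[
 v=e^{-(p+1)F-K\phi'}A,\qquad G=pF+K\phi'.
\]
By \eqref{eq:elementary}, $v\leq(A')^{np+n-1}e^{-K\phi'}$. So \eqref{eq:barrier} shows that $\sup v<\infty$ once $K\geq C$. We need no uniform bound for this supremum.

The Aubin--Yau inequality gives
\[
 \Delta_\omega\log A\geq\frac{\Delta_\beta F}{A}-CA'.
\]
Since $S(\omega)\geq-d$, we have $\Delta_\omega F=\tr_\omega\Ric(\beta)-S(\omega)\leq CA'+C$. Also $\Delta_\omega\phi'=n-A'$ and $\Delta_\beta\phi'\leq A$. For $K$ large but bounded, we obtain
\begin{equation}\label{eq:logv}
 \Delta_\omega\log v\geq\frac{\Delta_\beta G}{pA}+A'-C_2.
\end{equation}

Let $\eta$ be a cutoff function with compact support in $X\setminus Z$. We integrate \eqref{eq:logv} against $\eta^2v^p\omega^n$. Put
\[
 I=\int\eta^2v^p|\nabla\log v|_\omega^2\,\omega^n,\qquad I'=\int v^p|\nabla\eta|^2_\omega\,\omega^n.
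\]
The left-hand side contributes at most $-\frac p2I+2I'$.

For the first term on the right, note that $A^{-1}v^p\omega^n=v^{p-1}e^{-G}\beta^n$. We integrate by parts and complete the square in $\nabla G$. Using $|\cdot|^2_\beta\leq A|\cdot|_\omega^2$ on covectors, we get
\begin{align*}
 \frac1p\int\eta^2v^{p-1}e^{-G}\Delta_\beta G\,\beta^n
 &\geq-\frac1{4p}\int v^{p-1}e^{-G}\bigl|(p-1)\eta\nabla\log v+2\nabla\eta\bigr|_\beta^2\,\beta^n\\
 &\geq-\frac p2I-2I'.
\end{align*}
Hence $\int\eta^2v^p(A'-C_2)\,\omega^n\leq4I'$. Since $Z$ has zero capacity and $\sup v<\infty$, we can let $\eta$ increase to $1$ with $I'\to0$. It follows that
\[
 \int_Xv^p\omega^n\leq(C_2+1)\int_{\{A'\leq C_2+1\}}v^p\omega^n.
\]

On the set $\{A'\leq C_2+1\}$, inequalities \eqref{eq:elementary} give $F\geq-C$ and $A\leq Ce^F$. So $v^pe^F\leq Ce^{-pK\phi'}$ there. By \eqref{eq:barrier}, $\gamma\geq cd_x$ and \eqref{eq:volumes}, we conclude for large $K$ that
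\[
 \int_Xv^p\omega^n\leq C\int_Xe^{-pK\phi'}\beta^n\leq C\int_Xe^{-2ad_x}\nu\leq CV_x.
\]
By the multiplicity bound in Lemma \ref{lem:chart}, $\int_{\mathbb B}\Phi^*(v^p\omega^n)\leq C$. On $\mathbb B$, the form $\Phi^*\beta$ is uniformly equivalent to $\omega_\euc$. The functions $F\circ\Phi$ and $\phi'\circ\Phi$ are bounded, by Proposition \ref{prop:potential} and Lemma \ref{lem:chart}. This proves the assertion.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:partial}]
Let $X_\eps$ be the set of points $x$ considered in this section. By Proposition \ref{prop:deform}(i), its complement has $\mu$-measure at most $C_n\eps$. This suffices after rescaling $\eps$.

We work on $\mathbb B$ and omit $\Phi^*$. The function $\theta'=\log\sum_i|e_i/e_x|^2$ takes values in $[0,C]$. By Cauchy's estimates, all its derivatives are bounded on a smaller ball. In particular, $\omega_\FS\leq C\omega_\euc$ there. We now set
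\[
 F=\log(\omega^n/\omega_\euc^n)+\tau\theta',\qquad A=\tr_{\omega_\euc}\omega,\qquad S'=S(\omega)-\tau\tr_\omega\omega_\FS.
\]
Then $F$ and $S'$ are bounded, $\Delta_\omega F=-S'$, and $\Ric(\omega)\geq-\ddc F$. By Proposition \ref{prop:Lp}, both $A$ and $\tr_\omega\omega_\euc$ are bounded in every $L^p$.

The remaining step is the local estimate of \cite{CC21a}. We recall the argument, since $S'$ is only bounded here. Norms are taken with respect to $\omega$. The Bochner formula and the concavity of $\log\det$ give
\begin{align*}
 \Delta_\omega\bigl(e^{F/2}|\nabla F|^2\bigr)&\geq e^{F/2}\bigl(|\ddc F|^2-2\,\mathrm{Re}\langle\nabla S',\nabla F\rangle-\tfrac12S'|\nabla F|^2\bigr),\\
 \Delta_\omega A&\geq-A|\ddc F|-C.
\end{align*}
So the function $\Xi=1+A+e^{F/2}|\nabla F|^2$ satisfies
\[
 \Delta_\omega\Xi\geq-C(1+A)\Xi+\operatorname{div}Y,
\]
where $Y$ is a constant multiple of $S'e^{F/2}\nabla F$. In particular, $|Y|^2\leq C\Xi$. For $q\geq2$ and a cutoff function $\eta$, it follows that
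\[
 \int|\nabla(\eta\,\Xi^{q/2})|^2\omega^n\leq Cq^2\int\Xi^q\bigl((1+A)\eta^2+|\nabla\eta|^2\bigr)\omega^n.
\]
Fix a small $\delta=\delta(n)>0$. By H\"older's inequality and the $L^p$ bounds, the left-hand side controls the squared Euclidean $W^{1,2-\delta}$ norm of $\eta\,\Xi^{q/2}$. The right-hand side is controlled by the $L^{1+\delta}$ norm of $\Xi^q$ on the support of $\eta$. The Euclidean Sobolev inequality and Moser iteration thus bound $\Xi$ locally by its $L^1$ norm. That norm is locally bounded, as one sees by integrating $\Delta_\omega F=-S'$ against $\eta^2F\omega^n$.

On a smaller ball, $\omega$ is therefore uniformly equivalent to $\omega_\euc$ and $F$ is uniformly Lipschitz. By \cite{Wan12}, $\omega$ is bounded in a H\"older space. Linear elliptic estimates for $\Delta_\omega F=-S'$ and for the Monge--Amp\`ere equation then give (i). When $S'$ is constant, they give (ii) as well.

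Part (iii) is Proposition \ref{prop:potential}. For (iv), suppose that $\Phi(y)=\Phi(y')$. The local inverses of $\Phi$ at $y$ and $y'$ are two branches of $f$, so they differ by a diagonal unitary matrix $R$. Thus $y'=Ry$ and $\Phi\circ R=\Phi$ near $y$. This identity extends to the convex set $\mathbb B\cap R^{-1}\mathbb B$.

By (i), the image of $\Phi$ contains $B_\omega(x,c)$. So Theorem \ref{thm:partial} follows from Proposition \ref{prop:potential}, with $g_x=-\phi-C$ and $[D_x]=\ddc\ell$.
\end{proof}

\section{Consequences for moduli and semistability}\label{sec:consequences}

\subsection{Uniform regularity in moduli}\label{sec:moduli}

\begin{proof}[Proof of Corollary \ref{cor:csck}]
By Matsusaka's big theorem, a multiple of $L$ depending only on the Hilbert polynomial is very ample. The Hilbert polynomial also determines the volume and the scalar curvature. After rescaling, the triples in question therefore lie in a single class $\cK(n,d)$, with $\tau=0$. Theorem \ref{thm:main}(i) and (ii) bound the curvature and its derivatives on the image of $\Phi$, which contains a ball of definite radius about $x$.
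\end{proof}

\subsection{The collapsing directions}
For $\xi\in\R^n$, we write $e^{i\xi}$ for the diagonal matrix with entries $e^{i\xi_k}$.

\begin{corollary}\label{cor:alternative}
Let $(X_j,L_j,\omega_j)\in\cK(n,d)$, and let $\Phi_j$ be the charts of Theorem \ref{thm:main} at points of $X_{j,\eps}$. After passing to a subsequence, the centres $z_j$ converge to a point $z$, and $\Phi_j^*\omega_j$ converges in $C^1$ to a K\"ahler form $\omega_\infty$ on a ball $\mathbb B'$ about $z$. The convergence is smooth if the $\omega_j$ are twisted cscK. Moreover, one of the following holds:
\begin{enumerate}
\item the maps $\Phi_j$ are injective on $\mathbb B'$;
\item there is a nonzero subspace $\mathfrak a\subset\R^n$ such that the rotations $e^{i\xi}$, $\xi\in\mathfrak a$, act locally by holomorphic isometries of $\omega_\infty$ with isotropic orbits, and
\[
 \dist_{\omega_j}\bigl(\Phi_j(y),\Phi_j(e^{i\xi}y)\bigr)\longrightarrow0
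\]
for all $y\in\mathbb B'$ and all small $\xi\in\mathfrak a$.
\end{enumerate}
\end{corollary}

\begin{proof}
The convergence follows from Theorem \ref{thm:main}(i) and (ii). By (iii) and elliptic estimates, we may assume that the potentials $\phi_j\circ\Phi_j$ converge in $C^2$ to a potential $\phi_\infty$ of $\omega_\infty$.

Let $\Gamma_j$ be the set of diagonal unitary matrices $R$ with $|Rz_j-z_j|\leq(2C)^{-1}$ and $\Phi_j\circ R=\Phi_j$. It is closed under inverses, and under those products which satisfy the displacement bound. We may assume that $\Gamma_j$ converges to a compact set $\Gamma$. This is a closed local subgroup of the torus. Near the identity it therefore coincides with the image of a neighbourhood of $0$ in a subspace $\mathfrak a\subset\R^n$.

Suppose that $\mathfrak a\neq0$. The potential $\phi_j\circ\Phi_j$ is $\Gamma_j$-invariant, so $\phi_\infty$ is invariant under $\mathfrak a$. The invariant $1$-form $d^c\phi_\infty$ restricts to a closed form on each orbit, because the action is abelian. Hence the orbits are isotropic. Each small rotation $e^{i\xi}$ is a limit of elements of $\Gamma_j$, which proves (ii).

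Suppose that $\mathfrak a=0$ and that (i) fails on every ball about $z$. By Theorem \ref{thm:main}(iv), along a subsequence there are $R_j\in\Gamma_j\setminus\{1\}$ converging to some $R$ with $Rz=z$. All powers of $R$ lie in $\Gamma$, so $R$ has finite order $l$. If $R_j^l\neq1$ for infinitely many $j$, then powers of these matrices give nontrivial elements of $\Gamma$ arbitrarily close to $1$. So $R_j^l=1$, and hence $R_j=R$, for large $j$. Then $R_j\neq1$ fixes $z$ and satisfies $\Phi_j\circ R_j=\Phi_j$. This is impossible, since $\Phi_j$ is an immersion.
\end{proof}

\subsection{K-semistable manifolds}\label{sec:semistable}

\begin{proof}[Proof of Corollary \ref{cor:semistable}]
We first recall why $\omega_\tau$ exists. By Trusiani's regularisation theorem \cite[Corollary A]{Tru26}, K-semistability implies that the non-Archimedean Mabuchi functional is nonnegative on all finite-energy metrics; compare the argument in \cite[\S3]{Pap26}. By \cite[Theorem C]{BJ26}, the K-energy then has nonnegative slope along every finite-energy geodesic ray. By \cite{CC21b}, the continuity path has a solution for every $\tau>0$.

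For $\tau\in(0,1]$, the metrics $\omega_\tau$ are twisted cscK and lie in a single class $\cK(n,d)$. We apply Theorem \ref{thm:main} and Corollary \ref{cor:alternative}. In the charts, $\tr_{\omega_\tau}\omega_\FS$ is bounded by Theorem \ref{thm:main}(i). Hence $S(\omega_{\tau_j})\to\bar S$ there, and the limit has constant scalar curvature $\bar S$.
\end{proof}

\begin{thebibliography}{Bern09}

\bibitem[Aub78]{Aub78} T. Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. 102 (1978).

\bibitem[Ber09]{Ber09} R. Berman, \emph{Bergman kernels and equilibrium measures for line bundles over projective manifolds}, Amer. J. Math. 131 (2009).

\bibitem[Ber19]{Ber19} R. Berman, \emph{From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).

\bibitem[Bern98]{Bern98} B. Berndtsson, \emph{Prekopa's theorem and Kiselman's minimum principle for plurisubharmonic functions}, Math. Ann. 312 (1998).

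\bibitem[Bern06]{Bern06} B. Berndtsson, \emph{Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains}, Ann. Inst. Fourier 56 (2006).

\bibitem[Bern09]{Bern09} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).

\bibitem[BN19]{BN19} G. Binyamini and D. Novikov, \emph{Complex cellular structures}, Ann. of Math. 190 (2019).

\bibitem[BK07]{BK07} Z. B{\l}ocki and S. Ko{\l}odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[BJ26]{BJ26} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

\bibitem[CT06]{CT06} J. Cheeger and G. Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[CC21a]{CC21a} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (I): a priori estimates}, J. Amer. Math. Soc. 34 (2021).

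\bibitem[CC21b]{CC21b} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II): existence results}, J. Amer. Math. Soc. 34 (2021).

\bibitem[CW11]{CW11} X. Chen and B. Weber, \emph{Moduli spaces of critical Riemannian metrics with $L^{n/2}$ norm curvature bounds}, Adv. Math. 226 (2011).

\bibitem[CY75]{CY75} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).

\bibitem[DZ26a]{DZ26a} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint.

\bibitem[DZ26b]{DZ26b} T. Darvas and K. Zhang, \emph{Understanding entropy using Aubin--Yau deformations}, arXiv:2610.21198.

\bibitem[Del98]{Del98} H. Delin, \emph{Pointwise estimates for the weighted Bergman projection kernel in $\C^n$, using a weighted $L^2$ estimate for the $\bar\partial$ equation}, Ann. Inst. Fourier 48 (1998).

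\bibitem[DS06]{DS06} T.-C. Dinh and N. Sibony, \emph{Distribution des valeurs de transformations m\'eromorphes et applications}, Comment. Math. Helv. 81 (2006).

\bibitem[Don02]{Don02} S. K. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).

\bibitem[DS14]{DS14} S. K. Donaldson and S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).

\bibitem[Kis78]{Kis78} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).

\bibitem[Kis79]{Kis79} C. O. Kiselman, \emph{Densit\'e des fonctions plurisousharmoniques}, Bull. Soc. Math. France 107 (1979).

\bibitem[Li22]{Li22} Y. Li, \emph{Strominger--Yau--Zaslow conjecture for Calabi--Yau hypersurfaces in the Fermat family}, Acta Math. 229 (2022).

\bibitem[Li23]{Li23} Y. Li, \emph{Metric SYZ conjecture and non-Archimedean geometry}, Duke Math. J. 172 (2023).

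\bibitem[McC95]{McC95} R. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995).

\bibitem[Naz12]{Naz12} F. Nazarov, \emph{The H\"ormander proof of the Bourgain--Milman theorem}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2050 (2012).

\bibitem[Ohs88]{Ohs88} T. Ohsawa, \emph{On the extension of $L^2$ holomorphic functions II}, Publ. Res. Inst. Math. Sci. 24 (1988).

\bibitem[OT87]{OT87} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987).

\bibitem[Pap26]{Pap26} T. S. Papazachariou, \emph{An algebraic comparison of $\widehat{\mathrm K}$-stability and $\mathrm K^\beta$-stability}, arXiv:2609.15333.

\bibitem[SC92]{SC92} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).

\bibitem[Tia90]{Tia90} G. Tian, \emph{On Calabi's conjecture for complex surfaces with positive first Chern class}, Invent. Math. 101 (1990).

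\bibitem[TV05]{TV05} G. Tian and J. Viaclovsky, \emph{Moduli spaces of critical Riemannian metrics in dimension four}, Adv. Math. 196 (2005).

\bibitem[TZ26]{TZ26} G. Tian and K. Zhang, \emph{On the geometry of K-semistable manifolds}, arXiv:2612.01921.

\bibitem[Tru26]{Tru26} A. Trusiani, \emph{A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.

\bibitem[Wan12]{Wan12} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations}, Math. Res. Lett. 19 (2012).

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
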